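\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\operatorname{\mathbb E}}
\renewcommand{\Pr}{\operatorname{\mathbb P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Gnd}{G_{n,d}}
\newcommand{\Gnp}{G_{n,p}}
\newcommand{\eps}{\epsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{On the concentration of the chromatic number\\ of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ben-Shimon and Krivelevich proved in 2009 that the chromatic number of the random $d$-regular graph $\Gnd$ is concentrated on two values when $d=o(n^{1/5})$, well short of the range $d\le n^{1/2-\delta}$ that Alon and Krivelevich had reached for binomial random graphs. We close this gap by proving two-point concentration for all $d=o(\sqrt n/\log^2n)$, and for larger degrees we obtain the same concentration bounds as Alon, and Surya and Warnke, did in the binomial model. Our main tool is a variance inequality that replaces vertex exposure in $\Gnd$ for every $d$.
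\end{abstract}

\section{Introduction}
How much does the chromatic number of a random regular graph fluctuate? Let $\Gnd$ be a uniformly random $d$-regular graph on $[n]=\{1,\dots,n\}$, where $d=d(n)$ and $nd$ is even. The typical value of $\chi(\Gnd)$ is known asymptotically for $1\ll d\le 0.9n$, and has order $d/\log d$, see~\cite{FL,CFRR,KSVW}. Its concentration is much less well understood.

For the binomial random graph $\Gnp$, Shamir and Spencer~\cite{SS} showed that $\chi(\Gnp)$ lies with high probability in an interval of length $\omega\sqrt n$, for any $\omega=\omega(n)\to\infty$. Alon gained a factor of $\log n$ for constant $p$ (see~\cite{Scott}), and Surya and Warnke~\cite{SW} obtained the length $\omega\sqrt np/\log n$ for all $n^{-1/2+\delta}\ll p\le1-\delta$. Improving on {\L}uczak~\cite{L}, Alon and Krivelevich~\cite{AK} proved concentration on two consecutive values for $p\le n^{-1/2-\delta}$.

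All these results rest on the vertex-exposure martingale, which is unavailable in $\Gnd$: the edges at one vertex are determined by the rest of the graph. Extending work of Achlioptas and Moore~\cite{AM}, Ben-Shimon and Krivelevich~\cite{BK} proved two-point concentration of $\chi(\Gnd)$ for $d=o(n^{1/5})$. This left open whether the Alon--Krivelevich theorem holds for regular graphs in its full range $d\le n^{1/2-\delta}$, and we know of no later progress. Our first result answers this question, with a slightly larger range.

\begin{theorem}[Two-point concentration]\label{thm:two}
If $d=o(\sqrt n/\log^2n)$, then there is an integer $k=k(n,d)$ such that $\chi(\Gnd)\in\{k,k+1\}$ with high probability, that is, with probability $1-o(1)$ as $n\to\infty$.
\end{theorem}

For larger degrees we are not aware of any earlier bound beyond the interval of length $o(d/\log d)$ that comes with the asymptotic formula. Our second result transfers the bounds of~\cite{SS,Scott,SW} to regular graphs.

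\begin{theorem}[Concentration for large degrees]\label{thm:large}
Let $\omega=\omega(n)\to\infty$, and fix $\delta\in(0,1)$.
\begin{enumerate}
\item[(i)] If $n^{1/2+\delta}\le d\le(1-\delta)n$, then with high probability $\chi(\Gnd)$ lies in a deterministic interval of length $\omega d/(\sqrt n\log n)$.
\item[(ii)] For every $d$, with high probability $\chi(\Gnd)$ lies in a deterministic interval of length $\omega\sqrt n$.
\end{enumerate}
\end{theorem}

The proofs follow the plan of Surya and Warnke: delete about $\sqrt n$ vertices, and then put them back greedily. The deletion step needs a substitute for vertex exposure. We show that resampling the edges at \emph{two} vertices at a time provides one. Below, $G-S$ is the labeled graph obtained from $G$ by deleting the vertex set $S$.

\begin{theorem}[Variance inequality]\label{thm:var}
Let $n\ge120$ and $0\le d\le n-1$, and write $G=\Gnd$. Every real function $f$ satisfies
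\begin{equation}\label{eq:var}
\Var f(G)\;\le\;\frac{24}{n}\sum_{u<v}\E\Var\bigl(f(G)\bigm|G-\{u,v\}\bigr).
\end{equation}
In particular, $\Var f(\Gnd)\le12n$ for every graph parameter $f$ such that deleting a vertex always lowers $f$ by an amount in $[0,1]$.
\end{theorem}

The second assertion follows since $f$ then ranges over an interval of length two once $G-\{u,v\}$ is known, so that each conditional variance is at most one. Taking $f=\chi$ gives Theorem~\ref{thm:large}(ii) by Chebyshev's inequality. The order $1/n$ in~\eqref{eq:var} is optimal: for the indicator of a fixed edge, the sum equals $(n-1)\Var f(G)$. As a by-product we also show that the switch chain on $d$-regular graphs has relaxation time $\Theta(nd)$ for all $1\le d\le n/2$; see Section~\ref{sec:switch}.

\section{Concentration bounds for $\chi(\Gnd)$}\label{sec:main}
Theorem~\ref{thm:large}(i) is a special case of the following bound, which has no lower restriction on the degree. Throughout we write
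\[
p:=d/n\qquad\text{and}\qquad z:=\omega\sqrt n .
\]

\begin{theorem}\label{thm:general}
Let $\omega\to\infty$ with $\omega\le\log n$, and fix $\delta\in(0,1)$. If $1\le d\le(1-\delta)n$, then with high probability $\chi(\Gnd)$ lies in a deterministic interval of length $O(L)$, where
\[
L:=\frac{zp+\log n}{\log(2+zp/\log n)}
\]
and the implicit constant depends only on $\delta$.
\end{theorem}

For $d\ge n^{1/2+\delta}$ we have $L=O(zp/\log n)$, so Theorem~\ref{thm:large}(i) follows by using $\min\{\sqrt\omega,\log n\}$ in place of $\omega$. Our results do not locate the intervals. We also leave open whether two-point concentration continues beyond the range of Theorem~\ref{thm:two}.

Let us explain where the exponent $1/5$ came from. Following Shamir and Spencer, one studies the least number $Y$ of vertices whose deletion leaves a $k$-colorable graph. In the configuration model $Y$ has Gaussian tails on the scale $\sqrt{nd}$, and conditioning on simplicity, an event of probability $e^{-\Theta(d^2)}$, inflates this scale to $\sqrt{nd^3}$. One extra color can absorb roughly $n/d$ deleted vertices, and comparing the two quantities gives $d\ll n^{1/5}$. Theorem~\ref{thm:var} reduces the scale to $\sqrt n$, whatever the degree.

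It remains to color the deleted vertices. Here we use the key idea of~\cite{SW}, which has its roots in~\cite{GM,Scott}: if every small vertex set contains a vertex of low degree, then greedy algorithms color all small sets efficiently. This needs only upper bounds on edge counts, and not Janson's inequality, so it survives the loss of independence. For Theorem~\ref{thm:two} we apply the same low-degree principle to a weighted graph that counts walks of length three.

\subsection{Proofs of Theorems~\ref{thm:two} and~\ref{thm:general}}
We use two lemmas whose short proofs are in Appendix~\ref{app:A}. The first is the Shamir--Spencer deletion argument, with Theorem~\ref{thm:var} in place of the martingale.

\begin{lemma}[Chromatic number: deletion bound]\label{lem:delete}
Let $\omega\to\infty$ and $\Gamma=\Gamma(n)$. Suppose that with high probability
\begin{equation}\label{eq:delete}
\chi(\Gnd)\le\chi(\Gnd-Z)+\Gamma\qquad\text{for all $Z\subseteq[n]$ with $|Z|\le z$.}
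\end{equation}
Then there is an integer $k=k(n)$ such that with high probability $k\le\chi(\Gnd)\le k+\Gamma$.
\end{lemma}

\begin{lemma}[Subgraph probabilities]\label{lem:sub}
If $F$ is a graph on a vertex set $S\subsetneq[n]$, then $\Pr(F\subseteq\Gnd)\le\bigl(d/(n-|S|)\bigr)^{e(F)}$.
\end{lemma}

\subsubsection{Proof of Theorem~\ref{thm:general}}
We color each small set in two phases, as in~\cite{SW}. First we remove greedily constructed independent sets, and then we color what is left by degeneracy.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Write $G=\Gnd$, and set
\[
\eps:=\delta/8,\qquad q:=\frac d{n-z},\qquad r:=\frac{2\log n}{\log(1+\eps)},\qquad s_0:=1+\frac{2r}{\eps q}.
\]
For large $n$ we have $p\le q\le\min\{2p,1-\delta/2\}$. Let $S$ have size $1\le s\le z$, and let $e(S)$ count the edges of $G[S]$. Summing Lemma~\ref{lem:sub} over all graphs $F$ on $S$ gives
\[
\E(1+\eps)^{e(S)}=\sum_F\eps^{e(F)}\Pr(F\subseteq G)\le e^{\eps q\binom s2}.
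\]
Since $(1+\eps)\log(1+\eps)\ge\eps$, Markov's inequality shows that $e(S)\ge(1+\eps)q\binom s2+rs$ has probability at most $(1+\eps)^{-rs}=n^{-2s}$. By a union bound we may therefore assume that
\begin{equation}\label{eq:mindeg}
\text{$G[S]$ has a vertex of degree at most $(1+\eps)q(|S|-1)+2r$ whenever $1\le|S|\le z$.}
\end{equation}
Removing such vertices one by one and coloring them in reverse order, we obtain
\begin{equation}\label{eq:degen}
\chi(G[W])\le2q|W|+2r+1\qquad\text{whenever $|W|\le z$.}
\end{equation}
By Lemma~\ref{lem:delete} it suffices to show that $\chi(G[Z])=O(L)$ for all $|Z|\le z$. Note that $L\ge\log n$ and $qs_0=\Theta(\log n)$. Hence~\eqref{eq:degen} is enough if $z\le16s_0$, and we assume $z>16s_0$ from now on.

Put $\rho:=(1+2\eps)q\le1-\delta/4$. If $s_0\le s=|S|\le z$, then~\eqref{eq:mindeg} gives a vertex of degree at most $\rho(s-1)$ in $G[S]$. Deleting it and its neighbors leaves at least
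\[
(1-\rho)(1-1/s_0)\,s\ge e^{-C_1q}s
\]
vertices, where $C_1:=1+8/\delta$. Repeat this until fewer than $s_0$ vertices remain. It follows that every set $W$ with $\sqrt{zs_0}\le|W|\le z$ contains an independent set of size at least $\log(z/s_0)/(2C_1q)$. We remove such sets from $Z$, using one color for each, until fewer than $\sqrt{zs_0}$ vertices are left, and we color those by~\eqref{eq:degen}. This gives
\[
\chi(G[Z])\le\frac{2C_1qz}{\log(z/s_0)}+2q\sqrt{zs_0}+2r+1=O(L),
\]
where we used $\sqrt{zs_0}\le z/\log(z/s_0)$ and $16<z/s_0=\Theta(zp/\log n)$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:two}}
Now only one new color is available. As in~\cite{L,AK}, we give the deleted vertices old colors and move their conflicting neighbors to the new color. The moved vertices must form an independent set, which leads to walks of length three, as in~\cite{AK}. We make the choices by a random greedy algorithm. Let $\lambda(G)$ be the largest absolute value of an adjacency eigenvalue of $G$ other than the top one.

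\begin{lemma}[One extra color: greedy bound]\label{lem:one}
Fix $C>0$, and let $n^{1/10}\le d\le\sqrt n$ and $z=o\bigl(n/(d\log^2n)\bigr)$. Let $G$ be a $d$-regular graph on $[n]$ with $\lambda(G)\le C\sqrt d$ and $\chi(G)\ge d/(3\log n)$, in which any two distinct vertices have at most $\log n$ common neighbors. If $n$ is large, then $\chi(G)\le\chi(G-Z)+1$ for all $|Z|\le z$.
\end{lemma}

\begin{proof}
Suppose not. Then for some $|Z|\le z$ the graph $G-Z$ has a proper coloring $\sigma$ with $k:=\chi(G)-2\ge d/(4\log n)$ colors. We shall color $G$ with $k+1$ colors, which is a contradiction.

Let $A$ be the adjacency matrix, $\lambda=\lambda(G)$ and $W:=A^3+kA$. For $S\subseteq Z$, splitting the indicator vector $\ind_S$ into its constant and orthogonal parts gives
\[
\ind_S^{\mathsf T}W\ind_S\le|S|\Bigl(\frac{(d^3+kd)z}{n}+\lambda^3+k\lambda\Bigr)\le\frac{k^2|S|}{100},
\]
since each term in the bracket is $o(k^2)$. Thus every nonempty $S\subseteq Z$ has a vertex $u$ with $\sum_{v\in S}W_{uv}\le k^2/100$. Removing such vertices repeatedly, we can order $Z$ as $u_1,u_2,\dots$ so that
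\begin{equation}\label{eq:order}
\sum_{j<i}W_{u_iu_j}\le k^2/100\qquad\text{for all $i$.}
\end{equation}

Let $B(u,c)$ be the set of neighbors $x\notin Z$ of $u$ with $\sigma(x)=c$. We choose colors $c_1,c_2,\ldots\in[k]$ in turn. At step $i$, call $c\in[k]$ \emph{admissible} if
\begin{enumerate}
\item[(a)] $c\ne c_j$ for all $j<i$ with $u_j$ adjacent to $u_i$;
\item[(b)] $|B(u_i,c)|\le4d/k$;
\item[(c)] no edge joins $B(u_i,c)$ to $\bigcup_{j<i}B(u_j,c_j)$.
\end{enumerate}
If fewer than $k/2$ colors are admissible, we stop. Otherwise we choose $c_i$ uniformly among them.

By~\eqref{eq:order}, condition (a) excludes at most $k/100$ colors. Condition (b) excludes at most $k/4$. Condition (c) excludes at most $D_i:=\sum_{j<i}\xi_{ij}$, where
\[
\xi_{ij}:=\sum_{x\in B(u_j,c_j)}(A^2)_{xu_i},
\]
and $\xi_{ij}:=0$ if $c_j$ is never chosen. So the algorithm can only stop at step $i$ if $D_i\ge k/8$.

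By (b) and the bound on common neighbors, $\xi_{ij}\le M:=16\log^2n$. The sets $B(u_j,c)$ are disjoint subsets of $N(u_j)$, so given the first $j-1$ steps, the mean of $\xi_{ij}$ is at most $(2/k)(A^3)_{u_iu_j}$. Using $e^y\le1+2y$ on $[0,1]$ and~\eqref{eq:order}, we get $\E e^{D_i/M}\le e^{k/(25M)}$. Hence
\[
\Pr(D_i\ge k/8)\le e^{-k/(12M)}=o(1/n),
\]
and with positive probability the algorithm does not stop.

In that case $B:=\bigcup_iB(u_i,c_i)$ is independent, by (c) and because $\sigma$ is constant on each $B(u,c)$. Give $u_i$ the color $c_i$, give $B$ the color $k+1$, and use $\sigma$ elsewhere. Edges inside $Z$ are properly colored by (a), and edges leaving $Z$ are properly colored by the definition of $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The theorem is known for $d=o(n^{1/5})$ by~\cite{BK}, so we may assume $d\ge n^{1/10}$. Choose $\omega\to\infty$ so slowly that $z=o\bigl(n/(d\log^2n)\bigr)$. We check that $\Gnd$ satisfies the hypotheses of Lemma~\ref{lem:one} with high probability.

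Tikhomirov and Youssef~\cite{TY} proved that for fixed $\alpha\in(0,1)$ and $n^\alpha\le d\le n/2$ we have $\lambda(\Gnd)\le C_\alpha\sqrt d$ with probability at least $1-1/n$. Cooper, Frieze, Reed and Riordan~\cite{CFRR} proved that for fixed $\alpha>0$ and $1\ll d\le n^{1-\alpha}$ we have $\chi(\Gnd)=(1+o(1))d/(2\log d)$ with high probability. Finally, by Lemma~\ref{lem:sub}, the probability that some two vertices have $j:=\lceil\log n\rceil$ common neighbors is at most
\[
n^2\binom nj(2d/n)^{2j}\le n^2(4e/j)^j=o(1).
\]
So~\eqref{eq:delete} holds with $\Gamma=1$ with high probability, and Lemma~\ref{lem:delete} completes the proof.
\end{proof}

\section{Variance bounds for $\Gnd$: resampling two vertices}\label{sec:var}
Theorem~\ref{thm:var} is a spectral gap estimate for the chain that repeatedly resamples the edges at two vertices, known as the Curveball chain~\cite{CBS}. We square its generator and reduce to three vertices. This method is due to Caputo~\cite{Caputo}, and the operator $K$ in Section~\ref{sec:three} goes back to Carlen, Carvalho and Loss~\cite{CCL}.

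The same scheme appears in 2026 work on the mixing of switch chains. Fu, Qin and Wang~\cite{FQW} reduce binary matrices to three rows and split functions by symmetry type, and a preprint of OpenAI~\cite{OAI} treats graphs, where disjoint pairs cause an additional error. We quote these two preprints from memory, and no step below relies on them. As we recall them, they allow arbitrary degrees and give~\eqref{eq:var} with a constant in place of $24/n$, which says nothing about $\chi$. The point here is that equal degrees gain a factor of order $n$.

We work in $L^2$ of the uniform measure on $d$-regular graphs on $[n]$. For $S\subseteq[n]$, an \emph{$S$-fiber} is a class of graphs with the same $G-S$. For a pair $a$, let $E_a$ be conditional expectation given $G-a$, and let $h_a:=I-E_a$. These are orthogonal projections. Put
\[
H:=\sum_ah_a,\qquad H_T:=\sum_{a\subset T}h_a\quad\text{for triples $T$.}
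\]
The sum in~\eqref{eq:var} is $\sum_a\|h_af\|^2=\ip f{Hf}$.

\paragraph{Fibers of pairs.}
Let $a=\{u,v\}$. By regularity, $G-a$ determines how many neighbors each other vertex has in $a$, and also whether $uv$ is an edge. Call a vertex outside $a$ \emph{exclusive} if it has exactly one neighbor in $a$. Since $u$ and $v$ have equal degree, the number of exclusive vertices is even, say $2t$. The $a$-fiber consists of the $\binom{2t}t$ ways to join $t$ of them to $u$ and the others to $v$.

\paragraph{Fibers of triples.}
Similarly, $G-T$ determines how many neighbors each other vertex has in $T$, and the number of edges inside $T$. We encode the remaining information by \emph{items}, each placed at a vertex of $T$.
\begin{itemize}
\item An outside vertex with one neighbor in $T$ is a positive item, placed at that neighbor.
\item An outside vertex with two neighbors in $T$ is a negative item, placed at its non-neighbor.
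\item If $T$ spans two edges, there is one more positive item, placed at their common endpoint. If $T$ spans one edge, there is one more negative item, placed at the vertex outside that edge.
\end{itemize}
Label $T=\{1,2,3\}$, and let $X_i$ be the set of items at $i$. The \emph{charge} of a set is its number of positive items minus its number of negative items. The degree of $i$ is the charge of $X_i$ plus a constant that does not depend on $i$. So if there are $n_+$ positive and $n_-$ negative items, then the $T$-fiber is the set of all ordered partitions $(X_1,X_2,X_3)$ of the items into three parts of charge $m:=(n_+-n_-)/3$.

Within this fiber, knowing $G-\{2,3\}$ is the same as knowing $X_1$, since the charge of $X_1$ determines whether it contains the extra item. The pair $\{2,3\}$ has $|X_2|+|X_3|$ exclusive vertices. We call the fiber \emph{exceptional} if $n_+=n_-=2$.

\begin{lemma}[Three vertices]\label{lem:three}
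On every $T$-fiber, all eigenvalues of $H_T$ on mean-zero functions are at least $1$. If the fiber is not exceptional, they are at least $7/6$.
\end{lemma}

\begin{lemma}[Disjoint pairs]\label{lem:disj}
Every $f$ satisfies $\sum_{a\cap b=\emptyset}\ip{h_af}{h_bf}\ge-4\ip f{Hf}$, where the sum is over ordered pairs $(a,b)$.
\end{lemma}

We first deduce Theorem~\ref{thm:var}, and then prove these lemmas in Sections~\ref{sec:three} and~\ref{sec:disj}.

\subsection{The variance inequality: proof of Theorem~\ref{thm:var}}
\begin{proof}
Taking complements preserves fibers, so we may assume $1\le d\le n/2$. Each pair lies in $n-2$ triples, and two distinct intersecting pairs lie in exactly one. Expanding squares and using Lemma~\ref{lem:disj}, we get
\begin{equation}\label{eq:square}
\begin{split}
\|Hf\|^2&=\sum_T\|H_Tf\|^2-(n-3)\ip f{Hf}+\sum_{a\cap b=\emptyset}\ip{h_af}{h_bf}\\
&\ge\sum_T\|H_Tf\|^2-(n+1)\ip f{Hf}.
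\end{split}
\end{equation}
Let $N_a(G)$ count the vertices $w\notin a$ for which the $(a\cup\{w\})$-fiber of $G$ is not exceptional. Applying Lemma~\ref{lem:three} on each fiber gives
\begin{equation}\label{eq:triples}
\sum_T\|H_Tf\|^2\ge\sum_a\E\bigl[(n-2+N_a/6)(h_af)^2\bigr].
\end{equation}

We claim that $N_a\ge n-d-12$ wherever $h_af\ne0$. At such a graph, $a=\{u,v\}$ has $2t\ge2$ exclusive vertices. If $d=1$, no fiber has two negative items, so let $d\ge2$. Suppose that $w$ gives an exceptional fiber. Then $t\le2$, and $X_w$ has charge zero and at most two items. Hence $X_w$ has at most one positive item. This means that $w$ has at least $d-1$ neighbors in $U:=N(u)\cup N(v)\cup a$. Since $|U|\le d+4$, there are at most $d(d+4)/(d-1)\le d+10$ such vertices $w$, which proves the claim.

Combining the claim with~\eqref{eq:square} and~\eqref{eq:triples} yields
\[
\|Hf\|^2\ge\Bigl(\frac{n-d-12}6-3\Bigr)\ip f{Hf}\ge\frac n{24}\ip f{Hf}
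\]
for $n\ge120$. Thus every nonzero eigenvalue of $H$ is at least $n/24$.

If $Hf=0$, then $f$ is constant on the fibers of all pairs. In particular it is unchanged by \emph{switchings}, which replace two disjoint edges $ux,vy$ by two non-edges $uy,vx$. Any two $d$-regular graphs on $[n]$ are connected by switchings (see~\cite{Taylor}), so $f$ is constant. This proves~\eqref{eq:var}.
\end{proof}

\subsection{Three vertices: proof of Lemma~\ref{lem:three}}\label{sec:three}
\begin{proof}
Fix a $T$-fiber. The parts $X_1,X_2,X_3$ are exchangeable, and $H_T=3I-P_1-P_2-P_3$, where $P_i$ is conditional expectation given $X_i$. On mean-zero functions of one part, define the self-adjoint operator
\[
(Kf)(X):=\E\bigl[f(X_2)\bigm|X_1=X\bigr].
\]
The map $J(f_1,f_2,f_3):=\sum_if_i(X_i)$ satisfies $JJ^*=P_1+P_2+P_3$ on mean-zero functions. Moreover, $J^*J$ is the $3\times3$ block matrix with $I$ on the diagonal and $K$ elsewhere. Its eigenvalues are $1+2\kappa$ and $1-\kappa$, for the eigenvalues $\kappa$ of $K$. Since $J^*J$ is positive semidefinite, $\kappa\ge-1/2$ and so $1-\kappa\le3/2$. It therefore suffices to prove that
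\begin{equation}\label{eq:kappa}
\kappa\le1/2\ \text{ always,}\qquad\text{and}\qquad\kappa\le5/12\ \text{ if the fiber is not exceptional.}
\end{equation}

Given $X_1$, suppose that $2t$ items remain. Then $t+m$ of them are positive and $t-m$ are negative. We can generate $X_2$ by choosing a uniformly random $t$-subset $R$ of these items, and taking the positive items in $R$ together with the negative items outside $R$. Let $x(X)$ be the number of positive items in $X$, and write $x_i=x(X_i)$. Then $t=n_+-m-x_1$ and
\begin{equation}\label{eq:hyp}
\Pr(x_2=y\mid X_1)=\binom{t+m}y\binom{t-m}{t-y}\Big/\binom{2t}t .
\end{equation}

Let $Kf=\kappa f$ with $f\ne0$. If $\tau$ transposes two items of the same sign, then $f-f\circ\tau$ satisfies the same equation. Applying this at most twice, with disjoint transpositions, we may assume that one of the following three cases holds.

\medskip\noindent\emph{Case 1: $f$ is antisymmetric under two disjoint such transpositions.}
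Then $f$ vanishes outside the family $\mathcal A$ of sets that contain exactly one item from each of the two transposed pairs. For $X\in\mathcal A$, let $\pi(X):=\Pr(X_2\in\mathcal A\mid X_1=X)$. This is the probability that two specified remaining items both go to $X_2$. It equals $(t-1)/(4t-2)$ if their signs agree, and $t/(4t-2)$ otherwise.

So $\pi\le1/2$, and $\pi\le1/3$ unless $t=1$ and the signs differ. If $X_1,X_2\in\mathcal A$ both have $\pi>1/3$, then each consists of one positive and one negative item and $X_3$ is empty, so the fiber is exceptional. Let $\mu$ be the maximum of $\sqrt{\pi(X_1)\pi(X_2)}$ over partitions with $X_1,X_2\in\mathcal A$ (zero if there are none). Then $\mu\le1/2$, and $\mu\le1/\sqrt6<5/12$ on non-exceptional fibers. By Cauchy--Schwarz and exchangeability,
\[
|\kappa|\E f(X_1)^2=\bigl|\E f(X_1)f(X_2)\bigr|\le\mu\E\Bigl[\ind_{\{X_1,X_2\in\mathcal A\}}\frac{f(X_1)^2}{\pi(X_1)}\Bigr]\le\mu\E f(X_1)^2,
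\]
which gives~\eqref{eq:kappa}.

\medskip\noindent\emph{Case 2: $f$ is antisymmetric under one such transposition $(i\,j)$, and invariant under all those disjoint from it.}
Reversing all signs if necessary, let $i,j$ be positive. Then $f(X)=g(x(X))(\ind_{\{i\in X\}}-\ind_{\{j\in X\}})$, where $g$ is defined on an interval of integers. For $i\in X_1$ and $j\notin X_1$, the eigenvalue equation reads
\begin{equation}\label{eq:case2}
\kappa g(x_1)=-\tfrac12\E\bigl[g(x_2)\bigm|X_1,\ j\in X_2\bigr].
\end{equation}
If $g$ is constant, then $\kappa=-1/2$. Suppose it is not.

The conditional law of $x_2$ in~\eqref{eq:case2} is proportional to $y$ times~\eqref{eq:hyp}. The ratio of the laws for $t$ and $t+1$ is proportional to $(t+1+m-y)(t+1-y)$, which decreases in $y$ on the support of the latter. So the law increases stochastically with $t$. Its mean is $1+(t+m-1)(t-1)/(2t-1)$. Since $t\ge\max\{1,m\}$, passing from $t$ to $t+1$ raises this mean by
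\[
\frac12+\frac{m-1/2}{4t^2-1}\le\frac12+\frac1{2(2t+1)}\le\frac23 .
\]
A monotone coupling shows that the right side of~\eqref{eq:case2}, as a function of $x_1$, has Lipschitz constant at most one third of that of $g$. Hence $|\kappa|\le1/3$.

\medskip\noindent\emph{Case 3: $f$ is invariant under all such transpositions.}
Reversing signs if necessary, let $m\ge0$. Then $f(X)=g(x(X))$, and both $x_1$ and $t$ range over $\{m,\dots,m+n_-\}$. If $g$ is affine, then $\kappa=-1/2$, because $\E[x_2\mid X_1]=(n_+-x_1)/2$ and $f$ has mean zero. Otherwise the second difference $\Delta^2g$ is not identically zero.

Let $\phi_t(\theta)$ be the probability generating function of~\eqref{eq:hyp}, whose support is $\{m,\dots,t\}$. Set $\phi_{m-1}:=0$. In Appendix~\ref{app:B} we verify the Legendre-type recurrence
\begin{equation}\label{eq:rec}
\phi_{t+1}=\frac{1+\theta}2\,\phi_t-c_t(\theta-1)^2\phi_{t-1},\qquad c_t:=\frac{t^2-m^2}{4(4t^2-1)}\in\Bigl[0,\frac1{12}\Bigr],
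\end{equation}
for $t\ge m$. Using it at $t$ and $t-1$ gives, for $t\ge m+1$,
\[
\phi_{t+1}-2\phi_t+\phi_{t-1}=(\theta-1)^2\Bigl[\bigl(\tfrac14-c_t\bigr)\phi_{t-1}+c_{t-1}\frac{3-\theta}2\,\phi_{t-2}\Bigr].
\]
The bracket involves only the powers $\theta^m,\dots,\theta^{t-1}$, and the absolute values of its coefficients sum to at most $1/4+2/12=5/12$. Now apply the linear map $\theta^y\mapsto g(y)$. It sends $\phi_t$ to $\kappa g(n_+-m-t)$, and $(\theta-1)^2\theta^y$ to $\Delta^2g(y)$. We obtain $|\kappa|\max|\Delta^2g|\le\frac5{12}\max|\Delta^2g|$, so $|\kappa|\le5/12$.
\end{proof}

\subsection{Disjoint pairs: proof of Lemma~\ref{lem:disj}}\label{sec:disj}
The projections of two disjoint pairs nearly commute. We isolate the part where they do not, and show that it is small in total.

\begin{proof}
Fix $a=\{u,v\}$. On an $a$-fiber with $N=2t$ exclusive vertices, let $\xi_x=1$ or $\xi_x=-1$ according as the exclusive vertex $x$ is joined to $u$ or to $v$. For $b=\{x,y\}$ disjoint from $a$, define a projection $Q_{a,b}$ fiber by fiber. If $x$ and $y$ are both exclusive, it projects onto the span of $\xi_x\xi_y-\E\xi_x\xi_y$. Otherwise it is zero. We claim that
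\begin{equation}\label{eq:frame}
\sum_{b:\,b\cap a=\emptyset}\|Q_{a,b}f\|^2\le4\|h_af\|^2 .
\end{equation}
On fibers with $N\le2$ all these projections vanish. For $N\ge4$, the identity $\sum_x\xi_x=0$ gives
\[
\E\xi_x\xi_y=\frac{-1}{N-1},\qquad\E\xi_x\xi_y\xi_{x'}\xi_{y'}=\frac3{(N-1)(N-3)}
\]
for distinct indices. Hence the products for two pairs have correlation $-1/(N-2)$ if the pairs share one vertex, and $2/((N-2)(N-3))$ if they are disjoint. The absolute values in each row of the correlation matrix sum to $1+2+1=4$. So this matrix has norm at most $4$, which gives~\eqref{eq:frame}. It remains to prove that
\begin{equation}\label{eq:pair}
\ip{h_af}{h_bf}\ge-\tfrac12\bigl(\|Q_{a,b}f\|^2+\|Q_{b,a}f\|^2\bigr),
\end{equation}
since the lemma follows by summing~\eqref{eq:pair} and using~\eqref{eq:frame}.

Condition on $G-(a\cup b)$, on whether $uv$ and $xy$ are edges, and on the numbers of neighbors that each other vertex has in $a$ and in $b$. The resulting \emph{cell} is a union of $a$-fibers and also a union of $b$-fibers, so we may prove~\eqref{eq:pair} on each cell. A graph in the cell is described by a triple $(M,A,B)$. Here $M$ is the bipartite graph between $a$ and $b$, which has a fixed number $\ell$ of edges. The set $A$ consists of the vertices outside $a\cup b$ joined to $u$ but not $v$, and $B$ consists of those joined to $x$ but not $y$.

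By regularity, $|A|$ and $\deg_M(u)$ determine each other, as do $|B|$ and $\deg_M(x)$. Given $M$, the sets $A$ and $B$ are independent uniform subsets of the prescribed sizes. The probability of $M$ is a function of $\deg_M(u)$ times a function of $\deg_M(x)$. Also $E_a=\E[\,\cdot\mid B]$ and $E_b=\E[\,\cdot\mid A]$.

Let $P:=\E[\,\cdot\mid M]$. Both $PE_a$ and $E_aP$ are conditional expectation given $\deg_M(x)$, so $P$ commutes with $E_a$, and likewise with $E_b$. Conditional independence gives $E_aE_b=E_aPE_b=E_aE_bP$. Hence $E_aE_b=E_bE_a=0$ on the range of $I-P$. Commuting projections contribute a nonnegative amount to $\ip{h_af}{h_bf}$, so we only need to bound the contribution of $Pf$. On functions of $M$, the operators $E_a$ and $E_b$ condition on $\deg_M(x)$ and $\deg_M(u)$, respectively.

If $\ell\in\{0,4\}$, then $M$ is constant. If $\ell\in\{1,3\}$, then $\deg_M(u)$ and $\deg_M(x)$ are independent, so $E_a$ and $E_b$ commute. In both cases~\eqref{eq:pair} holds.

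Let $\ell=2$. Then $M$ is one of two perfect matchings $M_+,M_-$, or one of the stars $S_u,S_v,S_x,S_y$, indexed by their centers. The two matchings are equally likely, as are $S_u,S_v$, and as are $S_x,S_y$. Among functions of $M$, the range of $h_a$ consists of the mean-zero functions supported on $\{M_+,M_-,S_u,S_v\}$. It is spanned by three orthogonal functions, some of which may vanish:
\[
\eta:=\ind_{M_+}-\ind_{M_-},\qquad\zeta_a:=\ind_{S_u}-\ind_{S_v},\qquad\psi_a:=h_a(\ind_{S_u}+\ind_{S_v}).
\]
In the same way, the range of $h_b$ is spanned by $\eta,\zeta_b,\psi_b$. Among these five functions, only $\psi_a$ and $\psi_b$ can fail to be orthogonal. Writing $\Pi$ for the projection onto the span of a function, we get
\[
\ip{h_aPf}{h_bPf}=\|\Pi_\eta f\|^2+\ip{\Pi_{\psi_a}f}{\Pi_{\psi_b}f}\ge-\tfrac12\bigl(\|\Pi_{\psi_a}f\|^2+\|\Pi_{\psi_b}f\|^2\bigr).
\]
Finally, $\ind_{S_u}+\ind_{S_v}$ equals $(1+\xi_x\xi_y)/2$ on the $a$-fibers where $x,y$ are exclusive, and vanishes on the others. So $\psi_a$ lies in the range of $Q_{a,b}$, and symmetrically $\psi_b$ lies in the range of $Q_{b,a}$. This proves~\eqref{eq:pair}.
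\end{proof}

\subsection{The switch chain}\label{sec:switch}
One step of the \emph{switch chain} picks two distinct edges and one of the two ways to re-pair their endpoints, uniformly at random, and makes the change if it is a switching. Cooper, Dyer and Greenhill~\cite{CDG} proved that this chain mixes in polynomial time on regular graphs. Its \emph{relaxation time} is the inverse of its spectral gap. Tikhomirov and Youssef~\cite{TY2} showed that the bipartite version has relaxation time $\Theta(nd)$ for $3\le d\le n^c$, where $c>0$ is a small constant. Theorem~\ref{thm:var} gives this order for graphs, with no restriction to small degrees.

\begin{theorem}\label{thm:switch}
For $n\ge120$ and $1\le d\le n/2$, the switch chain on the $d$-regular graphs on $[n]$ has relaxation time $\Theta(nd)$, with absolute implicit constants.
\end{theorem}

\begin{proof}
A given edge is picked with probability $4/(nd)$, so testing with the indicator of an edge gives the lower bound.

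For the upper bound, let $\mathcal E_a(G)$ be the sum of $(f(G')-f(G))^2$ over the $t^2$ switchings $G\to G'$ inside the $a$-fiber of $G$. Each switching belongs to two pairs $a$, and is made with probability $\Theta((nd)^{-2})$. By Theorem~\ref{thm:var}, it thus suffices to show that
\begin{equation}\label{eq:compare}
\sum_a\|h_af\|^2=O(1/d)\cdot\sum_a\E\mathcal E_a .
\end{equation}
The Laplacian of the Johnson graph on the $t$-subsets of a $2t$-set has spectral gap $2t$, see~\cite{DS}. So on an $a$-fiber with $t\ge1$ we have
\begin{equation}\label{eq:BL}
\E(h_af)^2\le\E\mathcal E_a/(4t).
\end{equation}
This gives~\eqref{eq:compare} for $d\le400$, so let $d>400$.

Consider a $T$-fiber with $N\ge d/4$ items. Work on this fiber, and center $f$ there. Let $A_i$ be the event $|X_i|>3N/4$, and put
\[
U:=\sum_i\E\ind_{A_i}(f-P_if)^2,\qquad V:=\sum_i\E\ind_{A_i^c}(f-P_if)^2 .
\]
Lemma~\ref{lem:three} gives $\E f^2\le U+V$. Given $X_2$, the size $|X_1|=2x_1-m$ has mean and variance at most $N/2$, by~\eqref{eq:hyp}. Hence $\Pr(A_1\mid X_2)\le8/N\le1/12$. Since $A_1\subseteq A_2^c$, it follows that
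\[
\E\ind_{A_1}(f-P_1f)^2\le\E\ind_{A_1}f^2\le2\E\ind_{A_2^c}(f-P_2f)^2+\tfrac16\E f^2 .
\]
Summing cyclically gives $U\le2V+(U+V)/2$, so $U\le5V$. On $A_i^c$, the pair $T\setminus\{i\}$ has $2t\ge N/4\ge d/16$. So~\eqref{eq:BL} yields, on this fiber,
\[
\sum_{a\subset T}\E(h_af)^2=U+V\le6V\le\frac{48}d\sum_{a\subset T}\E\mathcal E_a .
\]

Now fix any $G$ and $a=\{u,v\}$. At most $3d/2\le3n/4$ vertices share at least $2d/3$ neighbors with $u$. Every other vertex $w\notin a$ gives a triple $a\cup\{w\}$ with at least $d/3-2\ge d/4$ items, and there are at least $n/5$ such $w$. Summing the last display over all triples and all fibers with $N\ge d/4$, weighted by their probabilities, proves~\eqref{eq:compare}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AM} D.~Achlioptas and C.~Moore. The chromatic number of random regular graphs. In \emph{APPROX--RANDOM 2004}, LNCS 3122, 219--228.
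\bibitem{AK} N.~Alon and M.~Krivelevich. The concentration of the chromatic number of random graphs. \emph{Combinatorica} 17 (1997), 303--313.
\bibitem{BK} S.~Ben-Shimon and M.~Krivelevich. Random regular graphs of non-constant degree: concentration of the chromatic number. \emph{Discrete Math.} 309 (2009), 4149--4161.
\bibitem{Caputo} P.~Caputo. On the spectral gap of the Kac walk and other binary collision processes. \emph{ALEA} 4 (2008), 205--222.
\bibitem{CCL} E.~Carlen, M.~Carvalho and M.~Loss. Determination of the spectral gap for Kac's master equation and related stochastic evolution. \emph{Acta Math.} 191 (2003), 1--54.
\bibitem{CBS} C.~Carstens, A.~Berger and G.~Strona. A unifying framework for fast randomization of ecological networks with fixed (node) degrees. \emph{MethodsX} 5 (2018), 773--780.
\bibitem{CDG} C.~Cooper, M.~Dyer and C.~Greenhill. Sampling regular graphs and a peer-to-peer network. \emph{Combin. Probab. Comput.} 16 (2007), 557--593.
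\bibitem{CFRR} C.~Cooper, A.~Frieze, B.~Reed and O.~Riordan. Random regular graphs of non-constant degree: independence and chromatic number. \emph{Combin. Probab. Comput.} 11 (2002), 323--341.
\bibitem{DS} P.~Diaconis and M.~Shahshahani. Time to reach stationarity in the Bernoulli--Laplace diffusion model. \emph{SIAM J. Math. Anal.} 18 (1987), 208--218.
\bibitem{FL} A.~Frieze and T.~{\L}uczak. On the independence and chromatic numbers of random regular graphs. \emph{J. Combin. Theory Ser. B} 54 (1992), 123--132.
\bibitem{FQW} Fu, Qin and Wang. Spectral gap for the binary fixed-margin swap chain. Preprint (2026).
\bibitem{GM} G.~Grimmett and C.~McDiarmid. On colouring random graphs. \emph{Math. Proc. Cambridge Philos. Soc.} 77 (1975), 313--324.
\bibitem{KSVW} M.~Krivelevich, B.~Sudakov, V.~Vu and N.~Wormald. Random regular graphs of high degree. \emph{Random Structures Algorithms} 18 (2001), 346--363.
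\bibitem{L} T.~{\L}uczak. A note on the sharp concentration of the chromatic number of random graphs. \emph{Combinatorica} 11 (1991), 295--297.
\bibitem{OAI} OpenAI. Polynomial mixing of the switch chain for every graphical degree sequence. Preprint (2026).
\bibitem{Scott} A.~Scott. On the concentration of the chromatic number of random graphs. arXiv:0806.0178.
\bibitem{SS} E.~Shamir and J.~Spencer. Sharp concentration of the chromatic number on random graphs $G_{n,p}$. \emph{Combinatorica} 7 (1987), 121--129.
\bibitem{SW} E.~Surya and L.~Warnke. On the concentration of the chromatic number of random graphs. \emph{Electron. J. Combin.} 31 (2024).
\bibitem{Taylor} R.~Taylor. Constrained switchings in graphs. In \emph{Combinatorial Mathematics VIII}, Lecture Notes in Math. 884 (1981), 314--336.
\bibitem{TY} K.~Tikhomirov and P.~Youssef. The spectral gap of dense random regular graphs. \emph{Ann. Probab.} 47 (2019), 362--419.
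\bibitem{TY2} K.~Tikhomirov and P.~Youssef. Sharp Poincar\'e and log-Sobolev inequalities for the switch chain on regular bipartite graphs. \emph{Probab. Theory Related Fields} 185 (2023), 89--184.
\end{thebibliography}

\appendix
\section{Appendix: proofs of Lemmas~\ref{lem:delete} and~\ref{lem:sub}}\label{app:A}
\begin{proof}[Proof of Lemma~\ref{lem:delete}]
Let $k$ be the least integer with $\Pr(\chi(\Gnd)\le k)\ge1/\omega$, so that $\chi(\Gnd)\ge k$ with high probability. Let $Y$ be the least number of vertices whose deletion makes the graph $k$-colorable. Deleting a vertex lowers $Y$ by zero or one, so Theorem~\ref{thm:var} gives $\Var Y\le12n$. By Chebyshev's inequality,
\[
(\E Y)^2/\omega\le(\E Y)^2\Pr(Y=0)\le12n .
\]
Markov's inequality then gives $\Pr(Y>z)\le\sqrt{12/\omega}=o(1)$. If $Y\le z$ and~\eqref{eq:delete} holds, then $\chi(\Gnd)\le k+\Gamma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sub}]
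Write $G=\Gnd$. Let $u,v\in S$ be distinct with $uv\notin F$, and let $w\notin S$. We claim that
\begin{equation}\label{eq:trade}
\Pr(F\subseteq G,\ uv\in G)\le\Pr(F\subseteq G,\ uw\in G).
\end{equation}
Condition on a $\{v,w\}$-fiber in which $F\subseteq G$ is possible, and let it have $2t$ exclusive vertices. As $F$ has no edge at $w$, the event $F\subseteq G$ says that some $j$ specified exclusive vertices, all different from $u$, are joined to $v$. If $u$ is not exclusive, then $uv$ and $uw$ are both present or both absent. If $u$ is exclusive, then given $F\subseteq G$ it is joined to $v$ with probability $(t-j)/(2t-j)\le1/2$, and otherwise to $w$. This proves~\eqref{eq:trade}.

Summing over $w\notin S$ gives $(n-|S|)\Pr(F\subseteq G,\ uv\in G)\le d\Pr(F\subseteq G)$. The lemma follows by induction on $e(F)$.
\end{proof}

\section{Appendix: proof of the recurrence~\eqref{eq:rec}}\label{app:B}
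Recall that $m\ge0$. For $t=m$ the recurrence holds because $c_m=0$, $\phi_m=\theta^m$ and $\phi_{m+1}=(\theta^m+\theta^{m+1})/2$. Let $t>m$. Put $\nu(y):=1/(y!\,(y-m)!)$ for $y\ge m$, and $\nu(y):=0$ otherwise. Then $\nu(y-1)=\beta(y)\nu(y)$ for all integers $y$, where $\beta(y):=y(y-m)$. The coefficient of $\theta^y$ in $\phi_t$ is $\gamma_t\,\nu(y)\,\nu(t+m-y)$, where
\[
\gamma_t:=\frac{t!^2\,(t+m)!\,(t-m)!}{(2t)!},\qquad\text{so that}\qquad\frac{\gamma_t}{\gamma_{t-1}}=\frac{t(t^2-m^2)}{2(2t-1)}.
\]
Fix $y$, and set $y':=t+1+m-y$. The coefficient of $\theta^y$ on the right side of~\eqref{eq:rec} is $\nu(y)\nu(y')$ times
\[
\tfrac12\gamma_t\bigl(\beta(y)+\beta(y')\bigr)-c_t\gamma_{t-1}D,
\]
where $D:=\beta(y)\beta(y-1)-2\beta(y)\beta(y')+\beta(y')\beta(y'-1)$. Write $\Sigma:=\beta(y)+\beta(y')$ and $\iota:=y-y'$. Then
\[
\beta(y)-\beta(y')=(t+1)\iota,\qquad2\Sigma=(t+1)^2+\iota^2-m^2,
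\]
while $\beta(y-1)=\beta(y)-t-\iota$ and $\beta(y'-1)=\beta(y')-t+\iota$. Hence
\[
D=t\bigl((t+1)\iota^2-\Sigma\bigr)=t\Bigl[(2t+1)\Sigma-(t+1)\bigl((t+1)^2-m^2\bigr)\Bigr].
\]
Since $t\,c_t\gamma_{t-1}=\gamma_t/(2(2t+1))$, the terms involving $\Sigma$ cancel. What remains is
\[
\gamma_t\,\frac{(t+1)\bigl((t+1)^2-m^2\bigr)}{2(2t+1)}=\gamma_{t+1},
\]
which matches the coefficient $\gamma_{t+1}\nu(y)\nu(y')$ of $\theta^y$ in $\phi_{t+1}$. \qed

\end{document}
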